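\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\su}{\mathsf u}
\newcommand{\sU}{\mathsf U}
\newcommand{\sv}{\mathsf v}
\newcommand{\spp}{\mathsf p}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title[Blow-up for water waves with vorticity]{Finite time blow-up for $3$d gravity waves\\ with small vorticity}
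\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small irrotational solutions of the $3$d free boundary Euler equations with gravity are global. Ginsberg and Pusateri proved that a vorticity of size $\e_1$ cannot destroy regularity before times of order $\e_1^{-1+}$. We show that this exponent is optimal, and that small data global regularity fails in the presence of vorticity. For every small $\e$ we construct smooth data of size $\e$, with a flat surface and compactly supported vorticity, whose vorticity becomes unbounded at time $1/\e$. Moreover, every small, smooth and localized irrotational wave has a perturbation of size $\e_1$, in the weighted norms of Ginsberg and Pusateri, that blows up at time $\e_1^{-1-}$. The surface remains a regular graph up to the singular time.

We extend the recent construction of smooth Euler singularities to a vortex in an ambient potential flow that is only H\"older continuous in time. A long time stability estimate for the waves and a topological fixed point argument then couple this unstable vortex to the free surface.
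\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We study an incompressible ideal fluid under unit gravity that fills the region
\[
\D_t=\{x=(x',y)\in\R^2\times\R:\ y<h(t,x')\}.
\]
The equations of motion are
\begin{equation}\label{ww}
\begin{aligned}
\pa_tv+v\cdot\nabla v+\nabla(p+y)&=0,&\div v&=0&&\text{in }\D_t,\\
p&=0,&\pa_th&=v\cdot(-\nabla h,1)&&\text{on }\pa\D_t.
\end{aligned}
\end{equation}
When the vorticity $\omega=\curl v$ vanishes, small localized data give global solutions, by the theorems of Wu \cite{Wu} and Germain--Masmoudi--Shatah \cite{GMS}.

Ginsberg and Pusateri \cite{GP} asked how long a solution stays regular if the data have size $\e_0$ and the vorticity has size $\e_1$. For small $\e_0$, and vorticity vanishing on the surface, they proved the lower bound $c\,\e_1^{-1+\delta}$. This leaves open whether the lifespan is ever finite. We prove the matching upper bound, both near the state of rest and near every small irrotational wave.

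As in \cite{GP}, the \emph{size} of a function is the sum of the $L^2$ norms of at most $N_0$ translation, rotation and dilation fields applied to it. For the vorticity the $L^{6/5}$ norms are added. Here $N_0$ is any fixed large integer. A more general statement is given in Theorem \ref{precise}.

\begin{theorem}\label{main}
\emph{(i)} There is a closed ball in $\{y<0\}$ with the following property. For every small $\e>0$ there are data with vorticity supported in this ball and
\[
h_0=0,\qquad|\pa^\alpha v_0(x)|\le C_\alpha\,\e\,\langle x\rangle^{-3-|\alpha|}\quad\text{for all }\alpha,
\]
whose solution is smooth on $[0,T_*)$, with $T_*=1/\e$, and satisfies
\begin{equation}\label{blow}
\limsup_{t\to T_*}\|\omega(t)\|_{L^\infty}=\infty.
\end{equation}

\emph{(ii)} For every $\delta\in(0,1)$ there is $\bar\e_0>0$ with the following property. Let $(\bar h_0,\bar v_0)$ be any smooth irrotational datum of size at most $\bar\e_0$, and let $0<\e_1\le\bar\e_0$. Then there is a smooth divergence free $v_0$ such that $v_0-\bar v_0$ and $\curl v_0$ have size at most $\e_1$, the vorticity has compact support in $\D_0$, and the solution with data $(\bar h_0,v_0)$ is smooth on $[0,T_*)$ and satisfies \eqref{blow}, with
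\[
T_*=\e_1^{-1-\delta}.
\]

In both cases the singularity forms at a single interior point. Up to time $T_*$ the velocity is bounded, the surface is a graph of small slope and curvature, and $-\pa_yp\ge1/2$ on it.
\end{theorem}

Together with \cite{GP}, this shows that near each small irrotational datum the shortest lifespan lies between $c\,\e_1^{-1+\delta}$ and $\e_1^{-1-\delta}$. The loss $\delta$ in (ii) comes only from the weights in the norms. The data are special: we do not claim that the singularity is stable or generic.

\subsection{Previous results}
We mention only the work closest to ours, and refer to \cite{GP} for more background.

\smallskip
{\it Local well-posedness}. The local theory with vorticity, under the Taylor sign condition, is developed in \cite{CL,Li,CS,ZZ,SZ,WZZZ,IPTT}.

\smallskip
{\it Global irrotational solutions}. After \cite{Wu,GMS}, Ifrim--Pineau--Tataru \cite{IPT} removed the localization of the data altogether.

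\smallskip
{\it The water waves problem with vorticity}. Lower bounds for the lifespan in $3$d were obtained in \cite{Gin,GP}; see Ionescu--Lie \cite{IL} for the Euler--Maxwell system. In $2$d there are long time results for constant vorticity \cite{IT}, and global solutions with a pair of point vortices \cite{SSW}. In the opposite direction, Hu--Luo--Yao \cite{HLY} and Tu \cite{Tu} proved growth of the vorticity gradient from small data in $2$d with surface tension. These results do not produce a singularity.

\smallskip
{\it Singularities}. The splash singularities of \cite{CCFGG,CS2} and the collapsing cavities of \cite{LY} are far from the flat equilibrium. For the Euler equations without a free surface, Elgindi \cite{El} proved blow-up from $C^{1,\alpha}$ data, and Chen--Hou \cite{CH} proved blow-up from smooth data at a rigid wall. Blow-up from smooth data without boundary was obtained recently by OpenAI \cite{OAI} on $\R^3$ (see Zheng's exposition \cite{Zh}) and by Alp\"oge--Buckmaster--Coiculescu \cite{ABC} on $\mathbb T^3$. Both use a cascade of the type introduced by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}.

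Our singularity has the same mechanism. The amplification of plane waves, the skewed profile and the two-point problem for the mean corrections are those of \cite{OAI,ABC}. An iteration on smoothed approximate solutions, with each wave cut off in time, is used in \cite{ABC}. These theorems cannot be applied to \eqref{ww} as they stand. The solutions are not known to be stable, and the free surface acts on a vortex of size $\e$ by an amount that does not vanish with $\e$ on the time scale $1/\e$. We therefore prove in full the version that we need, Proposition \ref{vortex}. Its new features are the rough ambient flow and the continuous dependence on that flow, with a fixed blow-up time. The other new ingredients are the estimate for the waves in Proposition \ref{waves} and the argument that couples the two.

\section{Strategy and main propositions}\label{strategy}

\subsection{General set-up and some ideas}
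Suppose that $\omega$ has compact support in $\D_t$. Let $U=\curl(-\Delta)^{-1}\omega$ be its Biot--Savart field in $\R^3$. Let $U^*(x)=RU(Rx)$ be the mirror image of $U$, where $R(x',y)=(x',-y)$. We write
\begin{equation}\label{split}
v=\su+U+U^*,\qquad\div\su=0,\quad\curl\su=0\quad\text{in }\D_t.
\end{equation}
With $\PP$ the Leray projection on $\R^3$, the vorticity equation reads
\begin{equation}\label{EH}
\pa_tU+\PP\big(\omega\times(U+H)\big)=0,\qquad\omega=\curl U,
\end{equation}
where $H=\su+U^*$ is a potential flow near $\supp\omega$. The proof has three parts.

\begin{itemize}
\item We regard $H$ as given and construct a solution of \eqref{EH} that blows up. Its initial value depends on the whole future of $H$.

\item The surface sees the vortex only through its far field, which is controlled by norms of $U$ that stay bounded at the singularity. This gives a stability estimate for the waves up to time $1/\e$. The waves oscillate rapidly on the time scale of the vortex, so the resulting bound on $H$ is only H\"older in time.

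\item We use Schauder's theorem to find an $H$ that agrees with the field produced by the actual solution of \eqref{ww}. This requires continuity, but no quantitative stability of the vortex.
\end{itemize}

\subsection{Initial data and main theorem}
Data and solutions are called \emph{smooth} if $h$ and $v$ belong to $H^\infty=\bigcap_lH^l$. We use the standard local theory \cite{CL,Li,CS,ZZ,SZ,WZZZ,IPTT} in the following form, where $N\ge6$ is a fixed large integer.

\smallskip
\noindent{\bf(LWP)} {\it A smooth divergence free datum with $\inf_{\pa\D_0}(-\pa_yp)>0$ has a unique maximal smooth solution. On compact time intervals it depends continuously on the datum. It can be continued as long as $\|h\|_{H^N}+\|v\|_{H^N}$ stays bounded and $-\pa_yp$ stays bounded below on the surface by a positive constant.}

\smallskip
Let $(\bar h,\bar v)$ be a smooth irrotational solution on $[0,1/\e]$, and set
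\begin{equation}\label{Z0}
Z_0(t)=\|\bar h(t)\|_{W^{N+10,\infty}}+\|\bar v(t)\|_{W^{N+10,\infty}},\qquad
\I=\int_0^{1/\e}Z_0\,dt+\sup_{t\le1/\e}tZ_0(t).
\end{equation}
For a depth $d$, let $c(t)$ be the trajectory of $\bar v$ starting at $(0,0,-d)$. We write $B_r$ for the ball of radius $r$ about the origin.

\begin{theorem}\label{precise}
For every $\mu\in(0,1]$ there are $c_0,C_0>0$, and a bounded set $\mathcal B\subset H^\infty(\R^3)$ of divergence free fields with curl supported in $B_3$, such that the following holds. Assume that $\e\le c_0$, that $Z_0\le c_0$ on $[0,1/\e]$, and that
\begin{equation}\label{depth}
d\ge\e^{-\mu}e^{C_0(1+\I)}.
\end{equation}
Then there is $U_0\in\mathcal B$ such that, with $U=\e\,U_0(\cdot-c(0))$, the solution of \eqref{ww} with data
\begin{equation}\label{data}
h(0)=\bar h(0),\qquad v(0)=\bar v(0)+U+U^*
\end{equation}
is smooth on $[0,1/\e)$ and satisfies \eqref{blow} with $T_*=1/\e$. On this interval
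\[
\|h-\bar h\|_{H^N}\le\e,\qquad\|v\|_{L^\infty}\lesssim Z_0+\e,\qquad-\pa_yp|_{\pa\D_t}\ge\tfrac12,\qquad\supp\omega\subset c(t)+B_3.
\]
All spatial derivatives of $\omega$ are bounded outside any neighborhood of one interior point.

If $(\bar h,\bar v)=0$ and $\mu=1$, then \eqref{depth} can be replaced by $d\ge e^{C_0}$.
\end{theorem}

No decay is assumed here. Thus the datum of any smooth global irrotational solution with $Z_0\le c_0$ is a limit in $H^\infty$ of data that blow up.

\begin{proof}[Proof of Theorem \ref{main}]
A compactly supported divergence free field has zero integral. The Biot--Savart formula therefore gives $|\pa^\alpha U_0|\le C_\alpha\langle x\rangle^{-3-|\alpha|}$ for $U_0\in\mathcal B$. Part (i) is then the last statement of Theorem \ref{precise}.

For (ii) we use the irrotational theory in the form given in \cite[Theorem 2.2 and Lemma 2.12, with $\e_1=0$]{GP}: if $N_0$ is large and $\bar\e_0$ is small, the solution $(\bar h,\bar v)$ is global and $Z_0(t)\le C\bar\e_0\langle t\rangle^{-1}$. Take
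\[
\e=\e_1^{1+\delta},\qquad\mu=\delta/(10N_0),\qquad d=\e^{-3\mu}.
\]
Since $\I\le C\bar\e_0\log(1/\e)$, condition \eqref{depth} holds when $\bar\e_0$ is small. The perturbation in \eqref{data} and its curl have size at most $C\e d^{N_0}$. This is at most $\e_1$ for small $\bar\e_0$, because $(1+\delta)(1-3\delta/10)>1$.
\end{proof}

\subsection{Strategy of the proof and main propositions}
From now on $\mu$ is fixed, and all constants may depend on it.

\subsection*{Step 1: A singular vortex in a given potential flow}
Let $\mathcal H$ be the space of bounded continuous fields on $[0,1]\times B_6$ with zero divergence and curl, with the topology of locally uniform convergence. We write $|H(t)|$ for the supremum over $B_6$, and $\|H\|_{C^\mu}$ for the H\"older norm in time with values in $L^\infty(B_6)$. For $\mu=1$ this is the Lipschitz norm.

\begin{prop}\label{vortex}
There are $\tau_0\in(0,1)$, $\e_*\in(0,1/10)$ and $C_*$ such that to every $H\in\mathcal H$ with
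\begin{equation}\label{Hsmall}
\|H\|_*:=\int_0^1|H(t)|\,dt+\|H\|_{C^\mu([\tau_0,1])}\le\e_*
\end{equation}
one can assign a divergence free solution $U[H]\in C^1([0,1);H^\infty)$ of \eqref{EH} with these properties.
\begin{itemize}
\item[(a)] $\supp\omega\subset B_3$, $|U|\le1/4$ and $\|U\|_{H^1}\le C_*$. The initial values $U[H](0)$ form a bounded subset $\mathcal B$ of $H^\infty$.
\item[(b)] The map $H\mapsto U[H]$ is continuous into $C([0,\tau];H^\infty)$ for every $\tau<1$.
\item[(c)] $\limsup_{t\to1}\|\omega(t)\|_{L^\infty}=\infty$, and all spatial derivatives of $\omega$ are bounded outside any neighborhood of one point.
\end{itemize}
\end{prop}

The proof occupies Sections \ref{secODE} and \ref{secVortex}.

\subsection*{Step 2: Estimates for the waves}
For a solution of \eqref{ww} decomposed as in \eqref{split}, we follow the point $c(t)$ and use the slow time $\tau=\e t$. Define
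\begin{equation}\label{slow}
\begin{gathered}
\widetilde U(\tau,x)=\e^{-1}U(t,c+x),\qquad
\widetilde G(\tau,x)=\e^{-1}(\su-\bar v+U^*)(t,c+x),\\
\bar H(\tau,x)=\e^{-1}\big(\bar v(t,c+x)-\bar v(t,c)\big).
\end{gathered}
\end{equation}
Then $\widetilde U$ solves \eqref{EH} with $H=\bar H+\widetilde G$. Since $|c(t)-c(0)|\le\I$, the point $c(t)$ stays at depth at least $d/2$.

\begin{prop}\label{waves}
Under the assumptions of Theorem \ref{precise}, with $c_0$ small and $C_0$ large, we have $\|\bar H\|_*\le\e_*/2$. Let $(h,v)$ be a smooth solution on $[0,t_*]$, with $t_*\le1/\e$, such that $h(0)=\bar h(0)$, $\su(0)=\bar v(0)$ and
\begin{equation}\label{apriori}
\supp\omega\subset c(t)+\overline{B_4},\qquad\|U\|_{H^1}+\|U\|_{L^\infty}\le(C_*+2)\e.
\end{equation}
Then $\|\widetilde G\|_{C^\mu([0,\e t_*])}\le\e_*/4$, and on $[0,t_*]$
\begin{equation}\label{wavebounds}
\|h-\bar h\|_{H^N}\le\e,\quad\|\su\|_{H^N}\lesssim\e+\|\bar v\|_{H^N},\quad\|\su\|_{L^\infty}\lesssim\e+Z_0,\quad-\pa_yp|_{\pa\D_t}\ge\tfrac12.
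\end{equation}
\end{prop}

This is proved in Section \ref{secWaves}. No bound on derivatives of the vorticity is assumed.

\subsection*{Step 3: The fixed point}
\begin{proof}[Proof of Theorem \ref{precise}]
The set $\mathcal C=\{G\in\mathcal H:\|G\|_{C^\mu([0,1])}\le\e_*/4\}$ is convex. It is compact, by interior estimates for harmonic functions and the Arzel\`a--Ascoli theorem. For $G\in\mathcal C$ the field $\bar H+G$ satisfies \eqref{Hsmall}. Take the data \eqref{data} with $U_0=U[\bar H+G](0)$. The initial domain is that of $\bar v$, and $v(0)-\bar v(0)=O(\e)$ in $H^N$. By \eqref{background} below and the elliptic equation for the pressure, $-\pa_yp=1+O(c_0)$ on the initial surface. Let $(h,v)$ be the maximal smooth solution, and set
\[
\Delta(\tau)=\sup_{[0,\tau]}\|\widetilde U-U[\bar H+G]\|_{H^N},\qquad\tau<1.
\]

Fix $c_*>0$ so small that $\Delta\le3c_*$ implies $|\widetilde U|\le1/2$ and $\|\widetilde U\|_{H^1}\le C_*+1$. As long as $\Delta\le3c_*$, the assumptions \eqref{apriori} hold by continuity. Indeed, while they hold, the vorticity in the variables \eqref{slow} starts in $B_3$ and travels a distance at most $1/2+\e_*<1$. By \eqref{wavebounds} and (LWP), the solution can therefore be continued as long as $\tau<1$ and $\Delta\le3c_*$.

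For $r\in[c_*,2c_*]$ let $\tau_r$ be the first time at which $\Delta=r$, and let $\tau_r=1$ if there is none. In the latter case $\widetilde G$ extends continuously to $\tau=1$. Define
\[
\Phi(G)(\tau)=\frac1{c_*}\int_{c_*}^{2c_*}\widetilde G\big(\min(\tau,\tau_r)\big)\,dr.
\]
By Proposition \ref{waves}, $\Phi$ maps $\mathcal C$ to itself.

The average over $r$ makes $\Phi$ continuous. Let $G_i\to G$. By Proposition \ref{vortex}(b) and (LWP), we have $\Delta_i\to\Delta$ and $\widetilde G_i\to\widetilde G$ on every compact subinterval of $[0,1)$ on which $\Delta<3c_*$. The monotone function $r\mapsto\tau_r$ is continuous outside a countable set. At an interior point of continuity, $\Delta<r$ before $\tau_r$, and $\Delta>r$ just after $\tau_r$ if $\tau_r<1$. Hence the corresponding times for $G_i$ converge to $\tau_r$. The uniform H\"older bound and dominated convergence give $\Phi(G_i)\to\Phi(G)$.

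By the Schauder--Tychonoff theorem, $\Phi$ has a fixed point $G$. On $[0,\tau_{c_*})$ we then have $G=\widetilde G$. Thus $\widetilde U$ and $U[\bar H+G]$ are smooth solutions of the same equation \eqref{EH} with the same datum. They agree, by the $L^2$ energy estimate for their difference. So $\Delta=0$ on this interval, which forces $\tau_{c_*}=1$. The conclusions now follow from Proposition \ref{vortex} and \eqref{wavebounds}.
\end{proof}

\subsection{Notation}
We set $(\nabla u)_{ij}=\pa_ju_i$ and $(b\otimes m)_{ij}=b_im_j$, so that $(\nabla u-\nabla u^T)\xi=\curl u\times\xi$. Dots denote time derivatives. Spatial norms of functions of time are bounded uniformly on the time interval under consideration. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1/2$ and supported in $|x|<1$, and use the same letter in one dimension.

\section{Amplification of plane waves}\label{secODE}
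In this section and the next we work on a short interval $[0,T]$. For a continuous matrix function $A(t)$, a \emph{wave for $A$} is a solution with $m,b\ne0$ of the Craik--Criminale system \cite{CC}
\begin{equation}\label{CC}
\dot m=-A^Tm,\qquad\dot b=-Ab+2\frac{m\cdot Ab}{|m|^2}m,\qquad m\cdot b=0.
\end{equation}
Its \emph{frame} is $e_1=m/|m|$, $e_2=b/|b|$, $e_3=\pm e_1\times e_2$. Its \emph{couplings} are the numbers $c_1=e_1\cdot Ae_2$ and $c_3=e_3\cdot Ae_2$ at time $T$. The sign of $e_3$ is chosen so that $c_3\ge0$.

\begin{defi}
Let $n_0$ be a large integer, fixed in Lemma \ref{ode}. For large $\lambda$ put $S=\lambda^{n_0}$ and $t_\lambda=T-\lambda^2S^{-1/2}$. A \emph{$\lambda$-shear} is a matrix function $B+b_0\otimes m_0$ on $[t_\lambda,T]$, where $\|B\|_{C^\mu}\le\lambda$ and $(m_0,b_0)$ is a wave for $B$ with
\[
|m_0(T)|\,|b_0(T)|=S,\qquad\lambda^{-1}\le c_3\le(\log\lambda)^{-4}c_1.
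\]
\end{defi}

Such a shear amplifies a new wave by more than any power of $\lambda$, and leaves it in position to act as the next shear; compare \cite{OAI,ABC}.

\begin{lemma}\label{ode}
If $n_0$ and then $\lambda$ are large enough, every $\lambda$-shear admits a positive weight $\gamma$ on $[t_\lambda,T]$ with
\begin{equation}\label{gamma}
\gamma\le S,\qquad\gamma\le Se^{-(\log\lambda)^2}\ \text{ on }[t_\lambda,t_\lambda+1/S],
\end{equation}
and the following property. Let $e_i$ and $c_i$ be the frame and couplings of $(m_0,b_0)$, and let $\eta=(2c_1/S)^{1/2}$. Suppose that $|A-B-b_0\otimes m_0|\le2/S$, and that $(m,b)$ is a wave for $A$ with
\[
|m-e_3|+|b-(e_2-\eta e_1)|\le1/S\quad\text{at }t=t_\lambda.
\]
Then:
\begin{itemize}
\item[(i)] every wave $(m,\tilde b)$ for $A$ satisfies $|\tilde b(t)|\le S\,\gamma(t)\gamma(t')^{-1}|\tilde b(t')|$ for $t'\le t$;
\item[(ii)] $m\cdot Ab>0$ on $[t_\lambda,T]$, and $|m(T)|\,|b(T)|\ge1/\gamma(t_\lambda)$;
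\item[(iii)] the couplings of $(m,b)$ satisfy $\lambda^{-7}\le c_3^+\le\lambda^{-2}c_1^+$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1: Reduction to a scalar equation}. Set
\[
\beta=c_3/c_1,\qquad s=\eta S(t-t_\lambda),\qquad P=\beta s^2/2,\qquad J=1+P^2.
\]
Primes denote derivatives in $s$, so $P'^2=2\beta P$. We have $\lambda^{-2}\le\beta\le(\log\lambda)^{-4}$. Time $T$ corresponds to $s_1=\sqrt{2c_1}\lambda^2$, where
\begin{equation}\label{Pfinal}
P(s_1)=c_3\lambda^4\in[\lambda^3,\lambda^5].
\end{equation}
Let $\E$ denote any quantity bounded by $\lambda^CS^{-\mu/2}$, with $C$ independent of $n_0$. We choose $n_0$ so large that the finitely many such errors below are less than $\lambda^{-10}$. Both $\eta$ and $(\eta S)^{-1}$ are of type $\E$. On the whole interval, $e_i\cdot Be_2=c_i+\E$ for $i=1,3$, and $|m_0||b_0|=S(1+\E)$. From \eqref{CC},
\[
\dot e_2=(e_1\cdot Be_2)e_1-(e_3\cdot Be_2)e_3,\qquad|\dot e_i|\lesssim\lambda.
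\]

Write
\[
m=M_1e_1+\eta M_2e_2+M_3e_3,\qquad b=\eta V_1e_1+V_2e_2+\eta V_3e_3,\qquad V=(V_1,V_2).
\]
Since $\eta^2S=2c_1$, the equation for $m$ becomes $M'=(-M_2,-\beta M_3,0)+\E|M|$. The propagator of the main part is polynomial in $s$, so
\[
M=(P,-P',1)+\E.
\]
The constraint $m\cdot b=0$ gives $V_3=P'V_2-PV_1+\E|V|$. Moreover,
\[
Ab=(c_1V_2+\E|V|)e_1+\eta S(V_1+\E|V|)e_2+(c_3V_2+\E|V|)e_3.
\]
It follows that
\begin{align}
m\cdot Ab&=c_1\big[(P+\beta)V_2-2P'V_1+\E|V|\big],\label{mAb}\\
|(m\times b)\cdot Ab|&=c_1\big|(\beta P-1)V_2^2+2V_1(V_1-PV_3)+\E|V|^2\big|.\label{triple}
\end{align}
The equation for $b$ becomes
\begin{equation}\label{Vsys}
V_1'=-V_2+\frac PJ\big[(P+\beta)V_2-2P'V_1\big]+\E|V|,\qquad V_2'=-V_1+\E|V|.
\end{equation}
Half of the term $-V_2$ comes from $Ab$, and half from $\dot e_1$. Without the errors, \eqref{Vsys} is equivalent to $V_1=-V_2'$ and
\begin{equation}\label{model}
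(JV_2')'=(1-\beta P)V_2.
\end{equation}

{\it Step 2: The scalar equation}. Let $q$ solve
\[
J^{1/2}q'=1+\frac{\beta P}{2J}-q^2,\qquad q(0)=1.
\]
By comparison, $1\le q\le(1+\beta/4)^{1/2}$. Using $J''=6\beta P$ and $J'^2=8\beta P^3$, one checks that
\[
Y=J^{-1/4}\exp\int_0^sqJ^{-1/2},\qquad\sigma:=\frac{Y'}Y=\frac q{J^{1/2}}-\frac{PP'}{2J},
\]
defines a solution $Y$ of \eqref{model} with $Y(0)=Y'(0)=1$. We have $|\sigma|\le2$, and $Y(r)\le\lambda^3Y(s)$ for $r\le s\le s_1$. Since $J\le2$ for $s\le(2/\beta)^{1/2}$, we also have $Y(s_1)\ge\lambda^{-3}\exp(\beta^{-1/2})$. Hence $\gamma=Y/Y(s_1)$ satisfies \eqref{gamma}.

A second solution of \eqref{model} is $Y(s)\int_r^s(JY^2)^{-1}$. Thus the propagator from $r$ to $s$ of the main part of \eqref{Vsys} is bounded by $\lambda^CY(s)/Y(r)$. By Duhamel's formula the same bound holds for the full system. This proves (i), because $\eta|V|\le|b|\le\lambda^C|V|$. For the given data, Duhamel's formula also gives
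\[
V=Y\big((-\sigma,1)+\E\big).
\]

{\it Step 3: The new couplings}. By \eqref{mAb}, $m\cdot Ab=c_1Y(P+\beta+2P'\sigma+\E)$. Since $2P'\sigma\ge-2\beta P^2/J\ge-\beta P$, this is at least $c_1Y(P+\beta)/2$. Also $|m|=J^{1/2}+\E$ and $|b|=Y(1+\E)$. This proves (ii), and shows that $c_1^+\ge c_1/3$.

Next, $V_1(V_1-PV_3)=Y^2(J\sigma^2+PP'\sigma+\E)$, and $J\sigma^2+PP'\sigma=q^2-\beta P^3/(2J)$. So \eqref{triple} equals
\[
c_1Y^2\big(2q^2-1+\beta P/J+\E\big),\qquad\text{where }1\le2q^2-1+\beta P/J\le1+\beta.
\]
Dividing by $|m||b|^2$ gives $c_1/(2P(s_1))\le c_3^+\le2c_1/P(s_1)$. Now (iii) follows from \eqref{Pfinal}.
\end{proof}

\section{Construction of the singular vortex}\label{secVortex}

\subsection{Approximate solutions and the inductive step}
Let $H$ be a potential flow on $[0,T]\times B_6$ with $\|H\|_{C^\mu}\le\e_\flat$, where $\e_\flat$ is small. We cut off its vector potential $-\int_0^1rx\times H(rx)\,dr$ outside $B_5$. This replaces $H$ by a divergence free field of compact support, unchanged in $B_5$, whose derivatives of order $l$ have $C^\mu$ norm at most $C_l\e_\flat$. For a divergence free $U\in C^1([0,T];H^\infty)$ we write
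\[
u=U+H,\qquad\omega=\curl U,\qquad f=\pa_tU+\PP(\omega\times u),\qquad\mathbf a=\pa_tU+u\cdot\nabla u,
\]
and denote the flow of $u$ by $X(t,a)$. The acceleration $\mathbf a$ omits $\pa_tH$, which need not exist.

\begin{defi}\label{approx}
We call $U$ \emph{$(K,Q)$-approximate} if, with $\rho=2-1/K$,
\begin{gather}
\|U\|_{H^l}\le K^{l+1}\ \ (l\le10Q),\qquad|\nabla X|\le K,\qquad\|f\|_{H^3}\le K^{-10Q},\label{A1}\\
|u|\le\rho,\qquad\supp\omega(t)\subset\overline{B_{\rho+2t}},\qquad|\nabla u|\le\rho\ \text{ for }|x|\ge\tfrac14,\qquad\xi\cdot(\nabla\mathbf a)\xi\ge-\rho|\xi|^2.\label{A2}
\end{gather}
It \emph{carries a $\lambda$-shear} if $\nabla u(t,X(t,0))$ is within $1/S$ of a given $\lambda$-shear on $[t_\lambda,T]$.
\end{defi}

Fix a smooth local solution $U_\flat$ of the Euler equations on $\R^3$, with datum in $C_c^\infty(B_1)$ and $\nabla U_\flat(0,0)\ne0$. We take it so small that $U_\flat$, its gradient and the gradient of its acceleration are bounded by $1/2$. Then fix $T\le1/24$, small depending only on $U_\flat$. If $K$ is large and $\e_\flat\le K^{-11Q}$, then $U_\flat$ is $(K,Q)$-approximate.

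\begin{prop}\label{step}
There is $Q_0$ such that the following holds for integers $Q_0\le Q\le Q'$ and $K\ge K(Q')$. Let $U$ be $(K,Q)$-approximate, and assume one of:
\begin{itemize}
\item[(I)] $U=U_\flat$ and $\e_\flat\le K^{-11Q}$; in this case put $t_0=0$.
\item[(II)] $U$ carries a $\lambda$-shear with $\lambda^{2n_0}\le K\le\lambda^{Q'}$; in this case put $t_0=t_\lambda$.
\end{itemize}
Then there is a $(K^{2Q},Q')$-approximate $U^+=U+w_{\rm low}+w_{\rm osc}$ that carries a $K^{20}$-shear, with
\begin{equation}\label{incr}
\|w_{\rm low}\|_{H^l}+\|w_{\rm osc}\|_{H^1}+|X^+(t,0)-X(t,0)|\le1/K,\qquad l\le\sqrt Q.
\end{equation}
The field $w_{\rm osc}$ is supported in $\{t\ge t_0,\ |x-X(t,0)|\le1/K\}$. If $U$ and its shear depend continuously on $H$, so do $U^+$ and its shear.
\end{prop}

Continuity is meant in $C^1([0,T];H^\infty)$ for $U$, and uniformly in time for $H$ and $(B,m_0,b_0)$.

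In the proof, exponents written $C$ depend only on $\mu$. Implicit constants may also depend on $Q'$ and on the order of differentiation. A function is \emph{tame} if, for every $l$, its spatial derivatives of order $l$ are $\lesssim K^{C(l+1)}$. We use the parameters
\[
\ell=K^{-C_1},\qquad\Lambda=K^{C_2},\qquad k=K^Q,\qquad\kappa=k^{1/100},
\]
where $n_0\ll C_1\ll C_2\ll Q_0$ are chosen in this order. Thus any fixed power of $\Lambda$ that occurs below is at most $\kappa$.

\subsection{Smoothing and Lagrangian coordinates}
Let $U_s$ be the convolution of $U$, at scale $K^{-2}$, with a kernel in $C_c^\infty(B_1)$ that has integral one and vanishing moments of orders $1,\dots,10Q$. By \eqref{A1},
\begin{equation}\label{moll}
\|U_s-U\|_{H^l}\lesssim K^{2l+1-10Q}\quad(l\le10Q),\qquad\|U_s\|_{H^l}\lesssim K^{2l+1}\quad(\text{all }l).
\end{equation}
We apply the same estimate to $\omega\times u$, whose $H^{10Q-1}$ norm is $\lesssim K^{10Q+C}$. This shows that the new residual $f_s$ and $\pa_t(U_s-U)$ are $\lesssim K^{C-10Q}$ in $H^3$. Also $\|f_s\|_{H^l}\lesssim K^{2l+C}$ for all $l$, so interpolation gives
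\begin{equation}\label{fs}
\|f_s\|_{H^l}\lesssim k^{-4}K^{2l}\quad\text{for all }l.
\end{equation}

If $w$ is a perturbation of $u$, the flow of $u+w$ is
\begin{equation}\label{comp}
X\circ Y,\quad\text{where $Y$ is the flow of }(\nabla X)^{-1}w\circ X.
\end{equation}
For $w=U_s-U$, Lemma \ref{flow} and \eqref{moll} show that $Y$ is within $k^{-1}$ of the identity in $C^1$. So $U_s$ satisfies \eqref{A2} with $\rho_s=\rho+1/(4K)$, and its flow has gradient at most $2K$.

We now drop the subscript $s$ from the fields and the flow, and set
\[
F=\nabla X,\qquad g=F^TF,\qquad A=(\nabla u)\circ X,\qquad\Omega=F^{-1}\omega\circ X.
\]
These functions, as well as $F^{-1}$ and $\dot F=AF$, are tame by Lemma \ref{flow}. We also have
\begin{equation}\label{Odot}
|\dot\Omega|=|F^{-1}(\curl f)\circ X|\le k^{-1},\qquad\|A(\cdot,0)\|_{C^\mu}\le K^{20}.
\end{equation}

We look for $U^+=U+w$ with $w\circ X=FW$ and $\div W=0$. Then $F^{-1}(\curl w)\circ X=\curl(gW)$. Write $\equiv$ for equality modulo gradients. Pulling back the new residual as a one-form gives
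\begin{equation}\label{res}
F^Tf^+\circ X\equiv F^Tf\circ X+\LL W+\mathcal Q(W,W),
\end{equation}
where
\[
\LL W=\pa_t(gW)+\Omega\times W,\qquad\mathcal Q(W,W')_i=W\cdot\nabla(gW')_i-\tfrac12W\cdot(\pa_ig)W'.
\]
Here we used $\curl(gW)\times W\equiv\mathcal Q(W,W)$.

\subsection{The leading wave}
For a constant unit vector $n$, put $m=F^{-T}n$, and let $\Pi$ be the orthogonal projection onto $m^\perp$. If $V\perp n$, then $(m,FV)$ solves \eqref{CC} exactly when
\begin{equation}\label{hom}
\dot V=-2F^{-1}\Pi AFV.
\end{equation}

\begin{lemma}\label{lead}
There are a unit vector $n$, a positive weight $\gamma\le K$ on $[t_0,T]$, and a solution $V^0\perp n$ of \eqref{hom} with $V^0(t_0)$ independent of $a$, such that the following holds for $|a|\le\ell$, with $b=FV^0$.
\begin{itemize}
\item[(i)] The propagator of \eqref{hom} on $n^\perp$ from $t'$ to $t\ge t'$ is bounded by $K^C\gamma(t)/\gamma(t')$, and $|V^0(t_0)|\le K^C\gamma(t_0)$. Here $C$ does not depend on $C_1$.
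\item[(ii)] $m\cdot Ab>0$, and $A+b\otimes m$ at $a=0$ is a $K^{20}$-shear.
\item[(iii)] In case \emph{(II)}, $\gamma\le Ke^{-(\log\lambda)^2}$ on $[t_0,t_0+1/K]$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (II), choose $n$ and $V^0(t_0)$ so that $m$ and $b$ are positive multiples of $e_3$ and $e_2-\eta e_1$ at $(t_0,0)$. For $|a|\le\ell$ and large $C_1$, we have $F(t_0,a)F(t_0,0)^{-1}=I+O(K^{-2})$, and $A(t,a)$ is within $2/S$ of the $\lambda$-shear. So Lemma \ref{ode} applies at each such label, with the same weight, after multiplying $m$ and $b$ by constants. Normalize $V^0$ so that $|m||b|=K^{20n_0}$ at $(T,0)$. The claims follow from Lemma \ref{ode} and \eqref{Odot}, since $\lambda^{-7}\ge K^{-20}$ and $\lambda^{-2}\le(20\log K)^{-4}$.

In case (I), take $\gamma=1$. The matrix $\nabla U_\flat(0,0)$ is nonzero and trace free, so we can fix a unit vector $e_2$ that is not one of its eigenvectors. Let $c\,e$ be the component of $A(T,0)e_2$ orthogonal to $e_2$, with $|e|=1$. For small $T$, the number $c$ is bounded below independently of $T$ and $K$. Choose $m$ and $b$ at $(T,0)$ along
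\[
e\cos(1/K)+(e_2\times e)\sin(1/K)\qquad\text{and}\qquad e_2,
\]
with the same normalization. The couplings are $c\cos(1/K)$ and $c\sin(1/K)$. For $|a|\le\ell$ we have $m\cdot Ab=|m||b|(c+O(T)+O(1/K))>0$. Finally, (i) holds because $|A|\le2$.
\end{proof}

\subsection{Two linear problems}
We use profiles $W(t,a,\theta)$, $2\pi$-periodic in $\theta$, which will be evaluated at $\theta=k\,n\cdot a$. On profiles, $\nabla$ means $\nabla_a+kn\pa_\theta$. For $\epsilon>0$ we define two classes.
\begin{itemize}
\item $W\in\M(\epsilon)$ if $W$ is independent of $\theta$ and $\|W(t)\|_{H^l}\lesssim\epsilon\Lambda^l$ for all $l$.
\item $W\in\OO(\epsilon)$ if $W$ is supported in $|a|\le\ell$ and $|\pa_{a,\theta}^lW|\lesssim\epsilon\gamma(t)\Lambda^l$ for all $l$. In case (II), $W$ must also vanish for $t\le t_0+1/(2K)$.
\end{itemize}
All profiles are continuous in $t$. We write $\M^1$ and $\OO^1$ when $\pa_tW$ belongs to the class as well. Derivatives in $a$ and $\theta$, tame factors and products cost a fixed power of $\Lambda$. A product with a factor in $\OO$ is in $\OO$. The $\theta$-average of an element of $\OO(\epsilon)$ is in both $\OO(\epsilon)$ and $\M(K\epsilon)$.

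The sets $\mathcal K_t=\{a:|X(t,a)|\le\rho_s+2t\}$ contain $B_1$ and $\supp\Omega(t)$. They increase with $t$, because $|u|\le2$.

The initial value problem for $\LL$ may lose an exponential of $K$. Leaving the initial value free reduces the loss to a power.

\begin{lemma}[Mean corrections]\label{mean}
For $r\in\M(\epsilon)$ there is a divergence free $V\in\M^1(\Lambda\epsilon)$, depending linearly on $r$, with $\LL V+r\equiv0$. If $\curl r(t)$ is supported in $\mathcal K_t$ for all $t$, so is $\curl(gV)(t)$.
\end{lemma}

\begin{proof}
Put $\alpha(t)=\int_0^tV$ and
\[
\mathcal AV=gV+\int_0^t\Omega\times V\,dt'+K^{10}\chi(a)\,\alpha(T).
\]
We claim that at each label $a$
\begin{equation}\label{coer}
\int_0^T\mathcal AV\cdot V\,dt\ge K^{-C}\int_0^T|V|^2dt.
\end{equation}
If $|a|\ge1/2$, the trajectory stays in $|x|\ge1/4$. There $F=I+O(T)$ and $\Omega$ is bounded by an absolute constant, so \eqref{coer} holds because $T$ is small.

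Let $|a|\le1/2$. Along the trajectory we then have $\omega=\curl u$. By \eqref{Odot} we may replace $\int_0^t\Omega\times V$ by $\Omega\times\alpha$, with an error $k^{-1}\int|V|^2$. Set $\xi=F\alpha$, so that $\xi(0)=0$ and $FV=\dot\xi-A\xi$. Write $A=A_U+A_H$ according to $u=U+H$. Then
\begin{align*}
(gV+\Omega\times\alpha)\cdot V&=(\dot\xi-A^T\xi)\cdot(\dot\xi-A\xi)\\
&=|\dot\xi|^2-\pa_t(\xi\cdot A_U\xi)+\xi\cdot(\dot A_U+A^2)\xi-\dot\xi\cdot(A_H+A_H^T)\xi.
\end{align*}
Here $\dot A_U+A^2=(\nabla\mathbf a-u\cdot\nabla\nabla H)\circ X\ge-3$ as a quadratic form, by \eqref{A2}. Since $\int|\xi|^2\le T^2\int|\dot\xi|^2$, the last two terms contribute at least $-\frac12\int|\dot\xi|^2$. The boundary term satisfies $|\xi\cdot A_U\xi|(T)\lesssim K^6|\alpha(T)|^2$, and is absorbed by the last term of $\mathcal A$. Finally, $\int|V|^2\le K^C\int|\dot\xi|^2$. This proves \eqref{coer}.

By the Lax--Milgram theorem there is a unique divergence free $V\in L^2_{t,a}$ with
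\begin{equation}\label{LM}
\PP\Big(\mathcal AV+\int_0^tr\,dt'\Big)=0.
\end{equation}
The projection $\PP$ commutes with difference quotients in $a$. So \eqref{coer} and the Leibniz rule give
\[
\|\nabla^lV\|_{L^2_{t,a}}\lesssim K^C\epsilon\Lambda^l+\sum_{i=1}^lK^{C(i+2)}\|\nabla^{l-i}V\|_{L^2_{t,a}}.
\]
For large $C_2$, induction yields $\|\nabla^lV\|_{L^2_{t,a}}\lesssim K^C\epsilon\Lambda^l$. Now \eqref{LM} controls $\PP(gV)$ at each time, and then $\PP(g\dot V)=-\PP(\dot gV+\Omega\times V+r)$. Since $g\ge K^{-C}$, the same induction at fixed time shows that $V\in\M^1(\Lambda\epsilon)$. Differentiating \eqref{LM} in $t$ gives the equation, and taking its curl gives the statement on supports.
\end{proof}

For a profile $V\perp n$ with zero $\theta$-average, let $\pa_\theta^{-1}V$ be its primitive with zero average. Define the divergence free profile
\[
V^\sharp=-k^{-1}\curl(n\times\pa_\theta^{-1}V)=V-k^{-1}\curl_a(n\times\pa_\theta^{-1}V).
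\]

\begin{lemma}[Oscillatory corrections]\label{osc}
If $r\in\OO(\epsilon)$ has zero average, there is $V\in\OO^1(\kappa\epsilon)$, with zero average and $V\perp n$, such that $\LL V^\sharp+r$ is in $\OO(\kappa^2\epsilon/k)$ modulo a gradient.
\end{lemma}

\begin{proof}
Solve
\[
\dot V=-2F^{-1}\Pi AFV-F^{-1}\Pi F^{-T}r,\qquad V(t_0)=0.
\]
The right side is orthogonal to $n$. Duhamel's formula and Lemma \ref{lead}(i) give $|V|\lesssim K^C\epsilon\gamma$. Derivatives are estimated by induction, as in the previous proof.

On the support of $V$ we have $\omega=\curl u$, and hence $\LL V=F^T(\pa_t+A)(FV)$. Therefore
\[
\LL V+r=F^T(I-\Pi)(2AFV+F^{-T}r)=\pi n,
\]
where the scalar $\pi\in\OO(\kappa\epsilon)$ has zero average. It remains to note that $\pi n\equiv-k^{-1}\nabla_a\pa_\theta^{-1}\pi$, and that $V^\sharp-V$ also carries a factor $k^{-1}$.
\end{proof}

\subsection{Reduction of the residual}
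Choose a periodic function $\phi$ with zero average such that
\begin{equation}\label{phi}
\phi'(0)=1,\qquad-\ell\le\phi'\le1,\qquad|\phi^{(l)}|\lesssim\ell^{-l}.
\end{equation}
For example, let $\phi'$ be a multiple of $\chi(\theta/\ell)$ minus its average over $[-\pi,\pi]$. In case (I) let $\vartheta=1$. In case (II) let $\vartheta(t)$ increase smoothly from $0$ to $1$ on $[t_0+1/(2K),t_0+1/K]$, with $|\dot\vartheta|\lesssim K$. Define
\[
W^0=k^{-1}\vartheta(t)\chi(a/\ell)\phi(\theta)V^0,\qquad r_{\rm cut}=k^{-1}\dot\vartheta(t)\chi(a/\ell)\phi(\theta)\,gV^0.
\]
Differentiating \eqref{hom} in $a$ and using Lemma \ref{lead}(i) shows that $W^0\in\OO^1(\kappa/k)$. By Lemma \ref{lead}(iii) and $K\le\lambda^{Q'}$, the profile $r_{\rm cut}$ and each of its derivatives in $(a,\theta)$ are smaller than any fixed power of $1/k$.

We construct divergence free profiles $W$, with $\curl(gW)$ supported in $\mathcal K_t$, such that
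\begin{equation}\label{inv}
\begin{gathered}
W-W^0\in(\M^1+\OO^1)(\kappa^{10}k^{-2}),\\
F^Tf\circ X+\LL W+\mathcal Q(W,W)\equiv\bar r+r^\circ+r_{\rm cut}.
\end{gathered}
\end{equation}
Here $\bar r\in\M(\epsilon)$, and $r^\circ\in\OO(\epsilon)$ has zero average. The choice $W=(W^0)^\sharp$ gives $\epsilon=\kappa^4k^{-2}$. This follows from \eqref{fs}, from the proof of Lemma \ref{osc}, and from $n\cdot W^0=0$.

Suppose that \eqref{inv} holds with $\epsilon\le\kappa^4k^{-2}$. With $\zeta=\Omega+\curl(gW)$, the curl of the residual is $\pa_t\zeta+\curl(\zeta\times W)$. Thus $\curl\bar r$ is supported in $\mathcal K_t$. Let $\bar V\in\M^1(\kappa\epsilon)$ be given by Lemma \ref{mean} for $\bar r$. Then let $V\in\OO^1(\kappa^4\epsilon)$ be given by Lemma \ref{osc} for the source
\[
r^\circ+k(n\cdot\bar V)\,g\,\pa_\theta W^0\in\OO(\kappa^3\epsilon),
\]
which has zero average. Replace $W$ by $W+\bar V+V^\sharp$.

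The new linear error is in $\OO(\kappa^5\epsilon/k)$. Each new quadratic term contains a factor $\bar V$ or $V^\sharp$. In the terms without the fast derivative $kn\pa_\theta$, the other factor has size at most $\kappa/k$. The remaining terms have the form $k(n\cdot W')g\pa_\theta W''$. They vanish when $W'=W^0$. The term with $W'=\bar V$ and $W''=W^0$ has been cancelled. When $W'=V^\sharp$ and $W''=W^0$, we gain $k^{-1}$ from $n\cdot V=0$. In every other term, the factor that multiplies the increment has size at most $\kappa^{10}k^{-2}$.

So \eqref{inv} holds again, with $\epsilon$ replaced by $\kappa^{16}\epsilon/k\le k^{-1/2}\epsilon$. We repeat this $50Q'$ times, set $\theta=k\,n\cdot a$, and let $U^+=U+w$, where $w\circ X=FW$.

\subsection{Proof of Proposition \ref{step}}
We first check \eqref{A1} with $K^{2Q}=k^2$ and $Q'$. From \eqref{res} and \eqref{inv},
\[
\|f^+\|_{H^3}\lesssim k^{4-25Q'},\qquad\|U^+\|_{H^l}\lesssim(k\kappa)^{l+1}.
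\]
For the flow we use \eqref{comp}. In the coordinates $(a_\perp,k\,n\cdot a)$, the field $W$ becomes $(W_\perp,k\,n\cdot W)$. Its $C^1$ norm in these coordinates is $\lesssim\kappa^{11}/k$, because $n\cdot W^0=0$. So in these coordinates its flow $Y$ is within $O(\kappa^{11}/k)$ of the identity in $C^1$. It follows that $|\nabla X^+|\lesssim Kk$, which completes \eqref{A1}, and that
\begin{equation}\label{center}
|Y(t,0)|+k|n\cdot Y(t,0)|\lesssim\kappa^{11}/k.
\end{equation}

Next, $(\mathbf a^+-\mathbf a)\circ X=(\pa_t+A)(FW)+W\cdot\nabla(FW)$. By \eqref{inv} and \eqref{CC},
\begin{align}
(\nabla w)\circ X&=\vartheta\chi(a/\ell)\phi'\,b\otimes m+O(k^{-1/2}),\label{gradw}\\
\nabla(\mathbf a^+-\mathbf a)\circ X&=2\vartheta\chi(a/\ell)\phi'\,\frac{m\cdot Ab}{|m|^2}\,m\otimes m+O(k^{-1/2}).\label{grada}
\end{align}
Since $m\cdot Ab>0$ and $\phi'\ge-\ell$, the matrix \eqref{grada} is bounded below by $-\ell K^C-O(k^{-1/2})$. Similarly, $\|w\|_{H^1}\lesssim K^C\ell^{3/2}+k^{-1/2}$. In both bounds $C$ is independent of $C_1$, so both quantities are $O(K^{-2})$.

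Let $w_{\rm osc}$ be the part of $w$ that comes from the class $\OO$. It has the stated support, which lies in $|x|<1/4$. Let $w_{\rm low}$ be the rest of $w$ together with the smoothing error. Then
\[
\|w_{\rm low}\|_{H^l}\lesssim k^{-1}\Lambda^{2l+1}+K^{2l+1-10Q}\lesssim K^{-2}\qquad\text{for }l\le\sqrt Q.
\]
With \eqref{center}, this proves \eqref{incr}. It also proves \eqref{A2}: we have $|w|\le k^{-1/2}$, the new vorticity is supported in $X(t,\mathcal K_t)$, and the new value of $\rho$ exceeds $\rho_s$ by at least $1/(2K)$.

By \eqref{center}, \eqref{gradw} and $\phi'(0)=1$,
\[
\nabla u^+(t,X^+(t,0))=(A+b\otimes m)(t,0)+O(k^{-1/2})\qquad\text{for }t\ge t_0+1/K.
\]
By Lemma \ref{lead}(ii), $U^+$ therefore carries a $K^{20}$-shear when $Q_0>40n_0$.

Finally, the parameters, the cutoffs, the time $t_0$ and the number of corrections do not depend on $H$. The vectors $n$ and $V^0(t_0)$ are given by explicit continuous formulas. Every other object is obtained by convolution, composition, differentiation, algebraic operations, the solution of an ordinary differential equation, or the inversion of a uniformly coercive operator. No time derivative of $H$ occurs in these operations. This gives the continuous dependence on $H$. \qed

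\subsection{Proof of Proposition \ref{vortex}}
Take $K_0\ge K(Q_0)$ large, $\e_\flat=K_0^{-11Q_0}$ and $U_0=U_\flat$. Set $K_{j+1}=K_j^{2Q_j}$. Let $Q_{j+1}=Q_j+1$ if $K_j\ge K(Q_j+1)$, and $Q_{j+1}=Q_j$ otherwise. Then $Q_j\to\infty$. Proposition \ref{step} gives $(K_j,Q_j)$-approximate fields $U_j$. For $j\ge1$ they carry $\lambda_j$-shears, with $\lambda_j=K_{j-1}^{20}$. The times $t_{\lambda_j}$ increase to $T$ and do not depend on $H$.

On $[0,T']$ with $T'<T$, all but finitely many oscillatory increments vanish. By \eqref{incr}, $U_j$ converges in $C([0,T'];H^\infty)$, uniformly in $H$. The limit $U$ solves \eqref{EH} and depends continuously on $H$. It is bounded in $H^1$ on $[0,T)$, and satisfies $|U|\le5/2$ and $\supp\omega\subset B_{5/2}$. The admissible fields $H$ form a compact set, so the values $U(0)$ are bounded in $H^\infty$.

At time $t_{\lambda_j}$, the shear gives $\|\curl U_j\|_{L^\infty}\ge\lambda_j^{n_0}/2$. The later oscillatory increments vanish at that time, and the other later increments are summable in $C^1$. So the vorticity of $U$ is unbounded. By \eqref{incr}, the supports of the oscillatory increments shrink to one point of $\{T\}\times\R^3$. This gives the bounds away from that point.

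It remains to allow an initial interval on which $H$ is only small in $L^1_t$. Equation \eqref{EH} can be written as $\pa_tU+\PP(u\cdot\nabla U+(\nabla H)^TU)=0$. The classical energy method applies to it, with
\[
\Big|\frac d{dt}\|U\|_{H^l}\Big|\le C_l\big(\|U\|_{H^3}+|H(t)|\big)\|U\|_{H^l}.
\]
So there is a fixed $T_1\le1/24$ such that $U$ extends backward to $[-T_1,0]$ whenever $\int_{-T_1}^0|H|$ is small. The extension has uniform $H^\infty$ bounds and depends continuously on $H$. If $T_1$ and the integral are small enough, then $|U|\le3$ and $\supp\omega\subset B_3$.

Finally, we map $[-T_1,T]$ affinely onto $[0,1]$ and multiply the velocities by $T+T_1\le1/12$. This gives the proposition, with $\tau_0=T_1/(T+T_1)$. \qed

\section{Estimates for the irrotational component}\label{secWaves}
In this section we prove Proposition \ref{waves}. We write $Z(t)=\e+Z_0(t)$, so that $Z\le2c_0$.

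\subsection{The background solution}
Let $\bar q=\bar p+y$. The function $\bar q+|\bar v|^2/2$ has gradient $-\pa_t\bar v\in L^2$. It is therefore harmonic, and its boundary value is $\bar h+|\bar v|^2/2$. We apply the maximum principle and Schauder estimates to this function, and then to its time derivative. Together with the kinematic condition, this gives
\begin{equation}\label{background}
\|\pa_t\bar h\|_{W^{N+2,\infty}}+\|(\pa_t\bar v,\nabla\bar q,\nabla\pa_t\bar q)\|_{W^{N+2,\infty}}\lesssim Z_0.
\end{equation}
The field $\bar v$ is harmonic in the ball of radius $d/4$ about $c(t)$. Hence
\[
|\bar H|+\e|\pa_\tau\bar H|\lesssim Z_0/(\e d).
\]
For $\tau\ge\tau_0$ we have $Z_0\lesssim\e\I$. By interpolation, $\|\bar H\|_*\lesssim\e^{-\mu}\I/d$. This is at most $\e_*/2$ when $C_0$ is large.

\subsection{Flattening of the domain and the equations}
Let $\varrho=\chi(z)h(t,x')$, and flatten $\D_t$ by $y=z+\varrho$, $z<0$. The derivatives in $(t,x',y)$ become
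\[
\pa_i^h=\pa_i-\frac{\pa_i\varrho}{1+\pa_z\varrho}\,\pa_z,\qquad i\in\{t,1,2,3\},\quad\pa_3=\pa_z.
\]
We flatten the background in the same way, using $\bar h$. We write $[f]$ for the difference between a quantity and its background value in these coordinates. In particular, $[\su]=\su-\bar v$. Set
\[
D(t)=\|[h]\|_{H^N(\R^2)}+\|[\su]\|_{H^N(z<0)}.
\]
We have $D(0)=0$, and we argue under the bootstrap assumption $D\le\e$.

In the strip $|y|<2$ we have $U+U^*=\nabla\Theta$, where $\Theta$ is harmonic, even in $y$, and decays at infinity. Define
\[
\sU=\chi(y)\nabla\Theta,\qquad\spp=\chi(y)\big(\pa_t\Theta+\tfrac12|\nabla\Theta|^2\big),\qquad\sv=\su+\sU,\qquad\mathbf n=(-\nabla h,1).
\]
Near the surface, \eqref{ww} takes the following form, with $q=p+y$:
\begin{equation}\label{forced}
\begin{aligned}
(\pa_t+\sv\cdot\nabla)\su+\nabla q&=-(\nabla\sU)^T\su-\nabla\spp,\qquad\div\su=0,\quad\curl\su=0,\\
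\pa_th&=\sv\cdot\mathbf n,\qquad q=h\qquad\text{on }\pa\D_t.
\end{aligned}
\end{equation}
Both $\pa_t\su$ and $\sv\cdot\nabla\su+(\nabla\sU)^T\su=\nabla(|\su|^2/2+\sU\cdot\su)$ are gradients in all of $\D_t$. We can therefore extend $q$ from a neighborhood of the surface so that \eqref{forced} holds in all of $\D_t$, with $\nabla q\in L^2$. The background solves \eqref{forced} with $\sU=0$ and $\spp=0$.

\begin{lemma}[The far field of the vortex]\label{far}
In every Sobolev space $H^l(\R^3)$,
\begin{equation}\label{farb}
\|\sU\|\lesssim\frac\e d,\qquad\|\pa_t\sU\|+\|\spp\|\lesssim\frac{\e Z}d,\qquad\|\pa_t\spp\|\lesssim\frac\e d\Big(Z^2+\|\pa_t\su\|_{L^2(c+B_5)}\Big).
\end{equation}
On $c+B_6$ we have $|U^*|+|\nabla U^*|\lesssim\e/d$ and $|\pa_tU^*|\lesssim\e Z/d$.
\end{lemma}

\begin{proof}
By \eqref{apriori}, $v=O(Z)$ in $(H^1\cap L^\infty)(c+B_5)$, and $\|\omega\times v\|_{L^2}\lesssim\e Z$. Recall that $\pa_t\omega=-\curl(\omega\times v)$ and $\pa_tU=-\PP(\omega\times v)$. We differentiate the first identity once more in time and integrate by parts twice. This shows that, as functionals on $C^2(c+B_5)$, the fields $\omega$, $\pa_t\omega$ and $\pa_t^2\omega$ have norms bounded by constant multiples of
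\[
\e,\qquad\e Z,\qquad\e\big(Z^2+\|\pa_t\su\|_{L^2(c+B_5)}\big).
\]
All three have zero integral. So their Biot--Savart fields decay like $|x-c|^{-3}$, and the potentials of these fields decay like $|x-c|^{-2}$, with all their derivatives. The $L^2$ norm of $|x-c|^{-2}$ on the strip is $O(1/d)$.
\end{proof}

The vertical component of $\sU$ vanishes at $y=0$. Its trace on the surface therefore gains a factor:
\begin{equation}\label{gain}
\|\sU_3(\cdot,h)\|_{H^N(\R^2)}\lesssim\e Z/d,\qquad\|(\pa_t\sU_3)(\cdot,h)\|_{L^2(\R^2)}\lesssim\e Z^2/d.
\end{equation}
This is the reason for including the mirror image in \eqref{split}.

In the estimates below, factors from the background are always placed in $L^\infty$, using \eqref{Z0} and \eqref{background}. Differences are placed in $L^2$-based spaces.

\begin{lemma}[Pressure and time derivatives]\label{ell}
We have
\begin{equation}\label{ellb}
\|\pa_t[h]\|_{H^{N-1}}+\|\nabla[q]\|_{H^{N-1}}+\|\pa_t[\su]\|_{H^{N-1}}+\|\nabla\pa_t[q]\|_{H^{N-2}}\lesssim D+\e/d.
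\end{equation}
The Taylor coefficient $\mathfrak a=-\pa_yp|_{\pa\D_t}=1-\pa_3^hq|_{z=0}$ satisfies $|\mathfrak a-1|+|\nabla_{t,x'}\mathfrak a|\lesssim Z$.
\end{lemma}

\begin{proof}
The first term is bounded using the kinematic condition and the trace theorem. Next, take the divergence of \eqref{forced} and flatten. This gives
\[
\div(\mathcal P\nabla q)=-\div\big(\mathcal P'(\sv\cdot\nabla^h\su+(\nabla\sU)^T\su+\nabla\spp)\big),\qquad q|_{z=0}=h,
\]
where $\mathcal P$ and $\mathcal P'$ are smooth functions of $\nabla\varrho$ that equal $I$ at $0$. Subtracting the equation for $\bar q$, we obtain $\Delta[q]=\div\mathbf g$ and $[q]|_{z=0}=[h]$. Since $H^{N-1}$ is an algebra,
\[
\|\mathbf g\|_{H^{N-1}}\lesssim Z\big(\|\nabla[q]\|_{H^{N-1}}+D+\e/d\big).
\]
The Dirichlet problem in the half-space gives $\|\nabla[q]\|_{H^{N-1}}\lesssim\|\mathbf g\|_{H^{N-1}}+\|[h]\|_{H^N}$. Since $Z$ is small, this bounds the second term in \eqref{ellb}. The third is then bounded by \eqref{forced}.

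It follows from \eqref{farb} that $\pa_t\spp=O(\e Z/d)$. Differentiating the Dirichlet problem in $t$ and repeating the argument in $H^{N-2}$ bounds the last term. The statement on $\mathfrak a$ follows from Sobolev embedding and \eqref{background}.
\end{proof}

\subsection{Energy estimates}
Let $\sv'$ be the horizontal part of $\sv$ on the surface. Suppose that
\begin{equation}\label{lin}
\begin{aligned}
(\pa_t+\sv\cdot\nabla)\mathbf u+\nabla\mathbf q&=R_1,&\div\mathbf u&=R_2&&\text{in }\D_t,\\
(\pa_t+\sv'\cdot\nabla)\mathbf h-\mathbf u\cdot\mathbf n&=R_3,&\mathbf q&=\mathfrak a\mathbf h&&\text{on }\pa\D_t.
\end{aligned}
\end{equation}
The boundary moves with $\sv$, so integration by parts gives
\begin{equation}\label{energy}
\begin{split}
\frac12\frac d{dt}\Big(\int_{\D_t}|\mathbf u|^2+\int_{\R^2}\mathfrak a\mathbf h^2\Big)
={}&\int_{\D_t}\Big(\tfrac12(\div\sv)|\mathbf u|^2+R_1\cdot\mathbf u+R_2\mathbf q\Big)\\
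&+\int_{\R^2}\Big(\tfrac12\big(\pa_t\mathfrak a+\div(\mathfrak a\sv')\big)\mathbf h^2+\mathfrak aR_3\mathbf h\Big).
\end{split}
\end{equation}

We apply this to Alinhac's good unknowns \cite{Al}, as in \cite{MR}. For a horizontal derivative $\pa^\alpha$ with $|\alpha|\le N$, put
\[
f^\alpha=\pa^\alpha[f]-\pa^\alpha[\varrho]\,\pa_3^hf.
\]
The expression $\pa_i^hf$ is a smooth function of the first derivatives of $f$ and $\varrho$. It differs from $\pa_if$ by quadratic terms, and its differential is $(f_1,\varrho_1)\mapsto\pa_i^hf_1-\pa_i^h\varrho_1\,\pa_3^hf$. By the chain rule,
\begin{equation}\label{alinhac}
\pa^\alpha[\pa_i^hf]=\pa_i^hf^\alpha+R.
\end{equation}
The remainder $R$ is supported in $z\ge-1$. Each of its terms is at least quadratic, contains a difference, and has at most $N$ derivatives on any difference. By \eqref{ellb}, $\|R\|_{L^2}\lesssim Z(D+\e/d)$ for the expressions that occur in \eqref{forced}. When $f=\su$ and $i\ne t$, the bound is $\|R\|_{L^2}\lesssim ZD$.

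Now apply $\pa^\alpha$ to the difference of the two systems \eqref{forced}. We find that $(\mathbf u,\mathbf q,\mathbf h)=(\su^\alpha,q^\alpha,\pa^\alpha[h])$ solves \eqref{lin}, with
\[
\|R_1\|_{L^2}+\|R_3\|_{L^2}\lesssim Z(D+\e/d),\qquad\|R_2\|_{L^2}\lesssim ZD.
\]
The condition $\mathbf q=\mathfrak a\mathbf h$ holds exactly. For $R_1$ and $R_2$ we used \eqref{alinhac} and \eqref{farb}. In $R_3$ at most $N-1$ derivatives fall on $[\su]$, so the trace theorem applies, and $\pa^\alpha\sU_3(\cdot,h)$ is bounded by \eqref{gain}. On the support of $R_2$ we have $\|\mathbf q\|_{L^2}\lesssim D+\e/d$, by \eqref{ellb} and the boundary value of $[q]$.

Let $E$ be the sum over $\alpha$ of the energies in \eqref{energy}. The flat divergence and curl of $[\su]$ are $O(ZD)$ in $H^{N-1}$, and they express $\pa_z[\su]$ in terms of horizontal derivatives. Since $Z$ is small, $E\approx D^2$. Hence
\[
\frac{dE}{dt}\lesssim Z\,E^{1/2}\big(E^{1/2}+\e/d\big),\qquad E(0)=0.
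\]
As $\int_0^{1/\e}Z\le1+\I$, Gronwall's inequality gives
\begin{equation}\label{Dfinal}
D(t)\lesssim\frac\e d\,e^{C\I}.
\end{equation}
For large $C_0$ this closes the bootstrap and proves \eqref{wavebounds}.

Near $c(t)$ the flattening is the identity. So \eqref{Dfinal}, \eqref{ellb} and Lemma \ref{far} give
\begin{equation}\label{Gb}
|\widetilde G|+\e|\pa_\tau\widetilde G|\lesssim e^{C\I}/d.
\end{equation}
By interpolation, $\|\widetilde G\|_{C^\mu}\lesssim\e^{-\mu}e^{C\I}/d$. Under \eqref{depth} this is at most $\e_*/4$.

\subsection{The case of water at rest}
Let $(\bar h,\bar v)=0$, $\mu=1$ and $d\ge e^{C_0}$. Then $Z=\e$, the point $c$ is fixed, and \eqref{Dfinal} and \eqref{Gb} still hold. It remains to improve the bound on $\pa_\tau\widetilde G$.

Differentiate \eqref{forced} in time, in the original coordinates. The triple $(\pa_t\su,\pa_tq,\pa_th)$ solves \eqref{lin} with $R_2=0$ and
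\[
R_1=-\pa_t\sv\cdot\nabla\su-\pa_t\big((\nabla\sU)^T\su+\nabla\spp\big),\qquad R_3=(\pa_th\,\pa_y\sv+\pa_t\sU)\cdot\mathbf n.
\]
Let $E_1$ be its energy. By \eqref{farb} and \eqref{gain},
\[
\|R_1\|_{L^2}+\|R_3\|_{L^2}\lesssim\e\big(E_1^{1/2}+\e^2/d\big).
\]
At $t=0$ we have $h=\pa_th=0$ and $\su=0$. Moreover $\pa_t\su=-\nabla q-\nabla\spp$ is orthogonal to $\nabla q$, since $q$ vanishes on the surface. So $E_1(0)^{1/2}\lesssim\e^2/d$.

By \eqref{energy} and Gronwall's inequality, $\|\pa_t\su\|_{L^2}\lesssim\e^2/d$ on $[0,t_*]$. Since $\pa_t\su$ is harmonic, this and Lemma \ref{far} give $|\pa_\tau\widetilde G|\lesssim1/d$. This completes the proof of Proposition \ref{waves}. \qed

\appendix
\section{Supporting material}
We used the following bound, which involves no exponential of $\|\nabla u\|_{L^\infty}$.

\begin{lemma}\label{flow}
Let $X$ be the flow of a divergence free field $u$ on $[0,T]$, with $T\le1$. Suppose that $|\nabla X|\le2K$ and $|\nabla^lu|\lesssim K^{Cl}$ for $1\le l\le L$. Then
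\[
|\nabla^lX|+|\nabla^lX^{-1}|\lesssim K^{C'l},\qquad1\le l\le L,
\]
where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
Since $\det\nabla X=1$, the propagator $\nabla X(t)\nabla X(t')^{-1}$ of the linearized flow is $O(K^3)$ for all $t,t'$. For $l\ge2$, the derivative $\nabla^lX$ solves the linearized equation with zero data. Its source is a sum of terms
\[
(\nabla^iu\circ X)\,\nabla^{l_1}X\cdots\nabla^{l_i}X,\qquad i\ge2,\quad l_1+\dots+l_i=l.
\]
Let $M=K^{2C+6}$. Assuming $|\nabla^{l'}X|\lesssim K^3M^{l'-1}$ for $l'<l$, such a term is $\lesssim K^{(C+3)i}M^{l-i}\le M^{l-1}$. Duhamel's formula then gives the same bound for $l'=l$. The argument applies equally to the backward flow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac. Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. {\em Comm. Partial Differential Equations} 14 (1989), 173--230.

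\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu. Finite-time singularity formation for the three-dimensional Euler equations. arXiv:2611.26772.

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano. Finite time singularities for the free boundary incompressible Euler equations. {\em Ann. of Math.} 178 (2013), 1061--1134.

\bibitem{CH} J. Chen and T. Y. Hou. Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis. arXiv:2210.07191.

\bibitem{CL} D. Christodoulou and H. Lindblad. On the motion of the free surface of a liquid. {\em Comm. Pure Appl. Math.} 53 (2000), 1536--1602.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa. Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force. Preprint, 2023.

\bibitem{CS} D. Coutand and S. Shkoller. Well-posedness of the free-surface incompressible Euler equations with or without surface tension. {\em J. Amer. Math. Soc.} 20 (2007), 829--930.

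\bibitem{CS2} D. Coutand and S. Shkoller. On the finite-time splash and splat singularities for the 3-D free-surface Euler equations. {\em Comm. Math. Phys.} 325 (2014), 143--183.

\bibitem{CC} A. D. D. Craik and W. O. Criminale. Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations. {\em Proc. Roy. Soc. London A} 406 (1986), 13--26.

\bibitem{El} T. M. Elgindi. Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$. {\em Ann. of Math.} 194 (2021), 647--727.

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah. Global solutions for the gravity water waves equation in dimension 3. {\em Ann. of Math.} 175 (2012), 691--754.

\bibitem{Gin} D. Ginsberg. On the lifespan of three-dimensional gravity water waves with vorticity. arXiv:1812.01583.

\bibitem{GP} D. Ginsberg and F. Pusateri. Long time regularity for 3d gravity waves with vorticity. arXiv preprint, January 2024.

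\bibitem{HLY} Z. Hu, C. Luo and Y. Yao. Small scale creation for 2D free boundary Euler equations with surface tension. {\em Ann. PDE} 10 (2024).

\bibitem{IPT} M. Ifrim, B. Pineau and D. Tataru. Rough global solutions for 3D gravity waves with nonlocalized data. arXiv:2611.36584.

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor. Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations. arXiv:2309.05625.

\bibitem{IT} M. Ifrim and D. Tataru. Two dimensional gravity water waves with constant vorticity: I. Cubic lifespan. {\em Anal. PDE} 12 (2019), 903--967.

\bibitem{IL} A. D. Ionescu and V. Lie. Long term regularity of the one-fluid Euler--Maxwell system in 3D with vorticity. {\em Adv. Math.} 325 (2018), 719--769.

\bibitem{Li} H. Lindblad. Well-posedness for the motion of an incompressible liquid with free surface boundary. {\em Ann. of Math.} 162 (2005), 109--194.

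\bibitem{LY} T. Luo and S. Yang. Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow. arXiv:2610.23605.

\bibitem{MR} N. Masmoudi and F. Rousset. Uniform regularity and vanishing viscosity limit for the free surface Navier--Stokes equations. {\em Arch. Ration. Mech. Anal.} 223 (2017), 301--417.

\bibitem{OAI} OpenAI. Finite time blowup for the Euler equation. Preprint, 2026.

\bibitem{SZ} J. Shatah and C. Zeng. Local well-posedness for fluid interface problems. {\em Arch. Ration. Mech. Anal.} 199 (2011), 653--705.

\bibitem{SSW} L. Su, Q. Su and S. Wang. Global regularity for 2D gravity water waves with two retreating point vortices. arXiv:2609.01250.

\bibitem{Tu} Y. Tu. Small scale creation in 2D gravity-capillary water waves with vorticity. arXiv:2604.19380.

\bibitem{WZZZ} C. Wang, Z. Zhang, W. Zhao and Y. Zheng. Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary. {\em Mem. Amer. Math. Soc.} 270 (2021), no. 1318.

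\bibitem{Wu} S. Wu. Global wellposedness of the 3-D full water wave problem. {\em Invent. Math.} 184 (2011), 125--220.

\bibitem{ZZ} P. Zhang and Z. Zhang. On the free boundary problem of three-dimensional incompressible Euler equations. {\em Comm. Pure Appl. Math.} 61 (2008), 877--940.

\bibitem{Zh} F. Zheng. Finite-time blowup of the Euler equation without forcing. arXiv:2610.02509.

\end{thebibliography}
\end{document}
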